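\documentclass[11pt]{article}
\usepackage{a4,amsfonts,amssymb,amsmath}

\def\proof{\noindent{\bf Proof:\quad}}
\def\qed{\hfill\rule{2.2mm}{2.2mm}\vspace{1ex}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\TT{\mathbb T}
\def\LL{\mathcal L}
\def\HH{\mathcal H}
\def\MM{\mathcal M}
\def\BB{\mathcal B}
\def\KK{\mathcal K}
\def\av{{\rm av}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\supp}{supp}

\title{On unconditional bases of exponentials\\ in weighted $L^2$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
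\maketitle

\begin{abstract}
This paper determines the weights $w$ on a bounded interval for which $L^2_w$ has an unconditional basis of complex exponentials: they are the weights that are bounded away from zero and infinity. No convexity or regularity of $w$ is assumed. Next, convex domains in $\RR^d$, $d\ge2$, are studied. It is shown that on a ball or a simplex there is no such basis for any weight whatever, which removes both the restriction to real frequencies and the restriction to Lebesgue measure from recent non-existence theorems. The proofs treat a basis as an invertible Laplace--Carleson embedding, and the weights that admit frames of exponentials are characterized along the way.
\end{abstract}

{\bf 2020 Subject Classification.} 42C15, 30B50, 44A10, 46B15, 93B05.

\section{Introduction and Notation}

Two subjects meet in this paper. The first is the search for bases of exponentials. The unconditional bases $(e^{\lambda t})$ in $L^2$ of a bounded interval are described in \cite{HNP,minkin}, and their exponents may lie arbitrarily far from the imaginary axis. This freedom matters once a weight is present. An exponential with a large real part is concentrated near the boundary, so one may hope to use it to compensate for a weight that degenerates there, or for the curvature of a domain in higher dimensions.

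The second subject is the theory of Laplace--Carleson embeddings of Jacob, Partington and Pott \cite{JPP}. They consider weights that are Laplace transforms of positive measures, for which the Laplace transform maps the weighted $L^2$ space isometrically into a weighted Bergman space, called a Zen space. Their embedding theorem is proved by cutting the underlying measure into blocks, each dominant at one scale, and splitting the embedding measure accordingly. Bases are not considered in \cite{JPP}. We shall see that a basis of exponentials forces this Zen space structure, and that a splitting into blocks then shows what bases cannot do.\\

Let $\Omega\subset\RR^d$ be bounded, open and convex. A {\em weight} on $\Omega$ is an integrable function $w$ that is positive almost everywhere. (If $w$ is not integrable, then $L^2_w(\Omega)$ contains no exponential.) For $\lambda=a+ib\in\CC^d$ and $t\in\RR^d$ put
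$$
e_\lambda(t)=e^{\lambda\cdot t},\qquad \mu_\lambda=\|e_\lambda\|_{L^2_w}^{-2},\qquad u_\lambda=\mu_\lambda^{1/2}e_\lambda .
$$
For $\Lambda\subset\CC^d$, the family $(u_\lambda)_{\lambda\in\Lambda}$ is a {\em frame} if there are $\alpha,\beta>0$ with
\begin{equation}\label{eq:frame}
\alpha\|f\|_{L^2_w}^2\le\sum_{\lambda\in\Lambda}|\langle f,u_\lambda\rangle_{L^2_w}|^2\le\beta\|f\|_{L^2_w}^2\qquad(f\in L^2_w(\Omega)).
\end{equation}
The family $(e_\lambda)_{\lambda\in\Lambda}$ is an unconditional basis precisely when $(u_\lambda)_{\lambda\in\Lambda}$ is a Riesz basis, that is, when in addition
\begin{equation}\label{eq:riesz}
\alpha\|c\|_{\ell^2}^2\le\Big\|\sum_{\lambda\in\Lambda}c_\lambda u_\lambda\Big\|_{L^2_w}^2\le\beta\|c\|_{\ell^2}^2\qquad(c\in\ell^2(\Lambda)).
\end{equation}
With $\LL f(z)=\int_\Omega e^{z\cdot t}f(t)\,dt$ and $\mu=\sum_{\lambda\in\Lambda}\mu_\lambda\delta_\lambda$, condition (\ref{eq:frame}) says that the Laplace--Carleson embedding
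$$
\LL:L^2_{1/w}(\Omega)\rightarrow L^2(\CC^d,\mu)
$$
is bounded above and below. We have a basis when it is also onto.

For real frequencies, that is, for $\Lambda\subset i\RR^d$, the role of the weight is settled by the following result \cite{lai,DuL}. We write $w\asymp w'$ if $w/w'$ is essentially bounded away from $0$ and $\infty$.

\begin{theorem}[Lai]\label{thm:lai}
Let $w$ be a weight on $\Omega$. Then the following are equivalent:
\begin{enumerate}
\item $L^2_w(\Omega)$ has a frame $(u_\lambda)_{\lambda\in\Lambda}$ with $\Lambda\subset i\RR^d$.
\item $w\asymp1$.
\end{enumerate}
\end{theorem}

Complex exponents behave differently. In Section \ref{sec:frames} we show that a frame exists if and only if $1/w$ is comparable to the Laplace transform of a positive measure. For example, $w(t)=1-t^2$ on $(-1,1)$ admits one.

Whether a degenerate weight on an interval can admit an unconditional {\em basis} has been investigated in a series of papers, for $w=e^{-h}$ with $h$ convex, and to our knowledge has remained open even for such weights. Section \ref{sec:weight} answers the question for all weights: a basis exists if and only if $w\asymp1$ (Theorem \ref{thm:interval}).

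In higher dimensions, the long-standing question whether a ball or a triangle has a Riesz basis of exponentials was recently answered in the negative, for real frequencies and $w\equiv1$ \cite{OC,wan}. In Section \ref{sec:shape} we prove that neither complex exponents nor weights change the answer (Theorem \ref{thm:shape} and Corollary \ref{cor:ball}). A consequence for control systems is given in Section \ref{sec:applic}.\\

After a translation and a dilation we assume that $\overline\Omega\subset(-1,1)^d$, and we regard $\Omega$ as a subset of the torus $\TT=[-\pi,\pi)^d$. We put $\HH=L^2(\TT,dt)$, with inner product $\langle\cdot,\cdot\rangle$, and $\eps_n(t)=e^{in\cdot t}$ for $n\in\ZZ^d$. Functions on $\Omega$ are extended by zero, bounded functions are identified with multiplication operators, and $J_\tau f=f(\cdot+\tau)$.

When $\lambda\in\Lambda$ is an index, $a$ and $b$ denote its real and imaginary parts, and $\Lambda_N=\{\lambda\in\Lambda:|a|\le N\}$. Let $\Lim$ be the limit as $R\to\infty$ along a fixed free ultrafilter on $\NN$, let $I_R=[-R,R]^d$, and put
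$$
\Av_n x_n=\Lim\frac1{(2R+1)^d}\sum_{n\in I_R}x_n,\qquad
\Av_\lambda x_\lambda=\Lim\frac1{(2R+1)^d}\sum_{b\in I_R}x_\lambda .
$$
Finally, let $\theta=(0,\dots,0,1)$ and write
$$
\Omega=\{(x,s):x\in\Omega',\ g^-(x)<s<g^+(x)\},
$$
with $g^-$ convex and $g^+$ concave. The graph of $g^+$ is denoted by $\partial^+\Omega$. The sets obtained in this way by permuting and reflecting coordinates cover $\partial\Omega$ up to surface measure zero. So a statement holds almost everywhere on $\partial\Omega$ once it is proved at $(x,g^+(x))$ for almost every $x\in\Omega'$. If $d=1$, then $\Omega'$ is a single point of measure one.

\section{Frames and Zen spaces}\label{sec:frames}

For a positive Borel measure $\nu$ on $\RR^d$ let
\begin{equation}\label{eq:W}
W(t)=\int_{\RR^d}e^{2a\cdot t}\,d\nu(a)\qquad(t\in\RR^d).
\end{equation}
This function is convex and lower semicontinuous, with values in $[0,\infty]$. Plancherel's theorem gives
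\begin{equation}\label{eq:zen}
\int_{\RR^d}\int_{\RR^d}|\LL f(a+ib)|^2\,db\,d\nu(a)=(2\pi)^d\int_\Omega|f|^2W\,dt,
\end{equation}
which is the Zen space isometry of \cite{JPP} in the present setting. Our first result says that these are the only weights of interest.

\begin{theorem}\label{thm:frames}
Let $w$ be a weight on $\Omega$. Then the following are equivalent:
\begin{enumerate}
\item $L^2_w(\Omega)$ has a frame $(u_\lambda)_{\lambda\in\Lambda}$ with $\Lambda\subset\CC^d$.
\item $w\asymp1/W$ on $\Omega$ for some function $W$ of the form (\ref{eq:W}).
\end{enumerate}
\end{theorem}

We obtain $\nu$ by averaging $\mu$ in the imaginary directions. Such averaging goes back to Landau \cite{landau}; compare also \cite{lai,DuL}. The next lemma controls the exponents with large real part.

\begin{lemma}\label{lem:decay}
Suppose that the upper estimate in (\ref{eq:frame}) holds.
\begin{enumerate}
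\item The number of points of $\Lambda$ in a unit cube of $\CC^d$ is uniformly bounded.
\item For $\psi\in C_c^\infty(\Omega)$ there is $\delta>0$ such that $|\psi u_\lambda|\le Ce^{-\delta|a|}$ and, for every $k$,
\begin{equation}\label{eq:decay}
|\langle\psi u_\lambda,\eps_n\rangle|\le C_k\,e^{-\delta|a|}(1+|n-b|)^{-k}\qquad(\lambda\in\Lambda,\ n\in\ZZ^d).
\end{equation}
For $\lambda\in\Lambda_N$ this holds for every $\psi\in C_c^\infty((-\pi,\pi)^d)$, with constants depending on $N$.
\item For compact $K\subset\Omega$ and $N\ge0$ there are finite constants $\eta_K(N)$, tending to $0$ as $N\to\infty$, such that
$$
\Big\|\sum_{|a|\ge N}c_\lambda u_\lambda\Big\|_{L^2(K,dt)}\le\eta_K(N)\|c\|_{\ell^2}.
$$
\end{enumerate}
\end{lemma}

\proof
(1) If $|\lambda-z|$ is less than a constant depending only on $d$, then $|e_\lambda-e_z|\le|e_z|/3$ on $\Omega$, and hence $|\langle u_z,u_\lambda\rangle_{L^2_w}|\ge1/2$. By (\ref{eq:frame}) there are at most $4\beta$ such $\lambda\in\Lambda$.

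(2) Choose $r>0$ so that the closed $3r$-neighbourhood of $\supp\psi$ lies in $\Omega$, and let $t\in\supp\psi$. On the ball of radius $r$ about $t+2ra/|a|$ (about $t$, if $a=0$) we have $a\cdot s\ge a\cdot t+r|a|$. The integrals of $w$ over such balls have a positive lower bound, by compactness. Hence $|u_\lambda(t)|\le Ce^{-r|a|}$. The derivatives of $\psi(t)\mu_\lambda^{1/2}e^{a\cdot t}$ obey the same bound up to powers of $1+|a|$, so integration by parts gives (\ref{eq:decay}) with $\delta=r/2$. The last assertion follows in the same way, since $\mu_\lambda$ is bounded on $\Lambda_N$.

(3) Take $\psi=1$ on $K$ and apply Schur's test to the matrix $\langle\psi u_\lambda,\eps_n\rangle$, using (1) and (2).
\qed

\noindent{\bf Proof of Theorem \ref{thm:frames}:}\quad
(1) $\Rightarrow$ (2). By Lemma \ref{lem:decay}(1), the formula
\begin{equation}\label{eq:nu}
\int m\,d\nu=(2\pi)^d\Av_\lambda\mu_\lambda m(a)\qquad(m\in C_c(\RR^d))
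\end{equation}
defines a positive measure $\nu$. For bounded continuous $m\ge0$ put
$$
W_m(t)=\int m(a)e^{2a\cdot t}\,d\nu(a),\qquad W=W_1 .
$$
By Lemma \ref{lem:decay}(2), the contribution of $|a|\ge N$ to this integral, and to the corresponding average in (\ref{eq:nu}), tends to $0$ locally uniformly in $\Omega$. In particular $W_m$ is finite and continuous on $\Omega$. We claim that
\begin{equation}\label{eq:average}
\Av_n\sum_{\lambda\in\Lambda}m(a)|\langle\psi\eps_n,u_\lambda\rangle|^2=\int_\Omega|\psi|^2W_m\,dt
\end{equation}
for all $\psi\in L^2(\Omega)$ with compact support in $\Omega$.

Suppose first that $\psi$ is smooth. By (\ref{eq:decay}), the sum over $n\in I_R$ and all $\lambda$ differs by $O(R^{d-1})$ from the sum over all $n$ and $b\in I_R$. By Parseval's identity the left side of (\ref{eq:average}) is therefore $(2\pi)^d\Av_\lambda\mu_\lambda m(a)\int|\psi|^2e^{2a\cdot t}dt$, which equals the right side. For compact $K\subset\Omega$, both sides are bounded quadratic forms on $L^2(K)$, the left one by Lemma \ref{lem:decay}(3). The claim follows by density.

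Now let $G$ be a measurable, relatively compact subset of $\Omega$. Apply (\ref{eq:frame}) to $f=1_Gw^{-1/2}\eps_n$ and use (\ref{eq:average}) with $\psi=1_Gw^{1/2}$. This gives $\alpha|G|\le\int_GwW\le\beta|G|$, so $\alpha\le wW\le\beta$ almost everywhere.

(2) $\Rightarrow$ (1). Applying (\ref{eq:zen}) to $\bar fw$, we see that the unit vectors $u_z$, $z=a+ib$, form a continuous frame for $L^2_w(\Omega)$ with respect to the $\sigma$-finite measure $\mu_z^{-1}\,db\,d\nu(a)$. Freeman and Speegle \cite{FS} proved that every bounded continuous frame of a separable Hilbert space can be sampled to give a discrete frame. The upper frame bound limits the number of repetitions of any one unit vector, so repetitions may be discarded.
\qed

\section{Bases and the boundary behaviour of the weight}\label{sec:weight}

The problem on the interval $(-1,1)$ has so far been studied for $w=e^{-h}$ with $h$ convex, by means of the entire function that generates the basis. Putintseva \cite{put} showed that $h$ is bounded if the exponentials form a Riesz basis without being normalized. For unconditional bases, Isaev, Yulmukhametov and Yunusov reached this conclusion under an extra hypothesis on the generating function \cite{IYY1}, and they excluded weights that decay at least like a power of $1-|t|$ \cite{IYY2}. Further sufficient conditions for non-existence are given in \cite{BMT}, and examples with $h$ of arbitrarily slow growth in \cite{ILY}. We use no generating function, and our argument works in every dimension.

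\begin{theorem}\label{thm:boundary}
Suppose that $(e_\lambda)_{\lambda\in\Lambda}$ is an unconditional basis of $L^2_w(\Omega)$, and define $W\asymp1/w$ by (\ref{eq:W}) and (\ref{eq:nu}). Then $W(p)<\infty$ for almost every $p\in\partial\Omega$. If $d=1$, then $W$ is finite at both endpoints.
\end{theorem}

In dimension one this gives a complete answer.

\begin{theorem}\label{thm:interval}
Let $w$ be a weight on a bounded interval $\Omega$. Then the following are equivalent:
\begin{enumerate}
\item $L^2_w(\Omega)$ has an unconditional basis of exponentials $(e^{\lambda t})_{\lambda\in\Lambda}$, $\Lambda\subset\CC$.
\item $w\asymp1$.
\end{enumerate}
\end{theorem}

\proof
(1) $\Rightarrow$ (2). The convex function $W$ is finite at the endpoints, so it is bounded above on $\Omega$. It is bounded below because $\nu\ne0$ and $\Omega$ is bounded.

(2) $\Rightarrow$ (1). Take the trigonometric system of the interval.
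\qed

The plan for Theorem \ref{thm:boundary} is as follows. To each multiplier of the basis we attach a function on $\Omega$, its diagonal. A multiplier commutes with small translations up to an error that passes through a thin boundary layer, and this forces its diagonal to have bounded variation. If $W$ is infinite on a substantial part of the boundary, then a splitting of $\nu$ into blocks produces a diagonal that oscillates infinitely often.

From here to the end of Section \ref{sec:shape} we fix a basis and {\em replace $w$ by $1/W$}, leaving $\mu_\lambda$, $u_\lambda$ and $\nu$ unchanged. Then (\ref{eq:frame}) and (\ref{eq:riesz}) hold with new constants $\alpha,\beta$, while Lemma \ref{lem:decay} and (\ref{eq:average}) are unaffected. The weight is now bounded, continuous and positive on $\Omega$.

\subsection{Diagonals of multipliers}

The functions $v_\lambda=w^{1/2}u_\lambda$ form a Riesz basis of $L^2(\Omega)\subset\HH$. For $m\in\ell^\infty(\Lambda)$ define operators on $\HH$ by
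$$
S_mf=\sum_\lambda m_\lambda\langle f,v_\lambda\rangle v_\lambda,\qquad Q_m=S_m(S_1+1_{\TT\setminus\Omega})^{-1}.
$$
Thus $Q_mv_\lambda=m_\lambda v_\lambda$ and $Q_m=0$ on $L^2(\TT\setminus\Omega)$. We have $\|Q_m\|\le\kappa\|m\|_\infty$, where $\kappa=(\beta/\alpha)^{1/2}$. Lemma \ref{lem:decay}(3) shows that, for compact $K\subset\Omega$ and $m'=m1_{\Lambda\setminus\Lambda_N}$,
\begin{equation}\label{eq:tail}
\|1_KQ_{m'}\|+\|S_{m'}1_K\|\rightarrow0\qquad(N\to\infty).
\end{equation}

For a bounded operator $X$ on $\HH$ put
$$
\tr X=\Av_n\langle X\eps_n,\eps_n\rangle,\qquad \|X\|_*=(\tr X^*X)^{1/2}.
$$
This is a positive functional, of a kind familiar from the theory of F{\o}lner sequences \cite{bedos}. It satisfies $\tr\phi=\int\phi\,dt$ for $\phi\in L^\infty(\TT)$, as well as $|\tr XY|\le\|X^*\|_*\|Y\|_*$ and $\|XY\|_*\le\|X\|\,\|Y\|_*$. Let
$$
\MM=\{X:\tr XY=\tr YX\mbox{ for all bounded }Y\}.
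$$
This is a unital $C^*$-algebra. By the Cauchy--Schwarz inequality it is also closed with respect to the seminorm $\|X\|_*+\|X^*\|_*$.

\begin{lemma}\label{lem:trace}
\begin{enumerate}
\item The algebra $\MM$ contains $L^\infty(\TT)$, the translations $J_\tau$, and all the operators $S_m$ and $Q_m$.
\item If $F\subset\TT$ is measurable and $Y,Y'\in\MM$, then $|\tr(Y1_FY')|\le\|Y1_FY'\|\,|F|$.
\end{enumerate}
\end{lemma}

\proof
(1) Operators that are diagonal in the basis $(\eps_n)$, such as $J_\tau$, clearly belong to $\MM$. So does multiplication by $\eps_k$, since $\Av_n$ is translation invariant. Hence $\MM$ contains all band matrices. Approximating in $L^2$ by trigonometric polynomials, we get $L^\infty(\TT)\subset\MM$.

Fix a real $\chi\in C_c^\infty((-\pi,\pi)^d)$ that equals $1$ near $\overline\Omega$. If $m$ is supported in some $\Lambda_N$, then $S_m=w^{1/2}\tilde S_mw^{1/2}$, where
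\begin{equation}\label{eq:Stilde}
\tilde S_mf=\sum_\lambda m_\lambda\langle f,\chi u_\lambda\rangle\chi u_\lambda .
\end{equation}
By Lemma \ref{lem:decay} the matrix of $\tilde S_m$ decays rapidly away from the diagonal. So $\tilde S_m$ is a norm limit of band matrices, and $S_m\in\MM$. For general $m$, with $m'$ as in (\ref{eq:tail}),
$$
\|S_{m'}\|_*\le(2\pi)^{d/2}\|S_{m'}1_K\|+\beta\|m\|_\infty|\Omega\setminus K|^{1/2}.
$$
Hence $\|S_{m'}\|_*\to0$ as $N\to\infty$, and the same holds for the adjoint. Thus $S_m\in\MM$. Since a $C^*$-subalgebra is closed under inversion, $Q_m\in\MM$ as well.

(2) Put $X=Y1_FY'$, $Y_1=1_FY'$ and, for $\epsilon>0$,
$$
P_\epsilon=Y_1^*(Y_1Y_1^*+\epsilon)^{-1}Y_1\in\MM .
$$
Then $P_\epsilon\ge0$ and $\tr P_\epsilon=\tr\big((Y_1Y_1^*+\epsilon)^{-1}Y_1Y_1^*\big)\le\tr1_F=|F|$. Therefore
$$
|\tr XP_\epsilon|=|\tr P_\epsilon^{1/2}XP_\epsilon^{1/2}|\le\|X\|\,|F|.
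$$
Also $\|Y_1-Y_1P_\epsilon\|\le\epsilon^{1/2}$, so $XP_\epsilon\to X$ in norm as $\epsilon\to0$.
\qed

Factoring $\phi$ into two functions of equal modulus, we find that $|\tr(\phi Q_m)|\le\|Q_m\|\,\|\phi\|_{L^1}$. There is therefore a unique $q_m\in L^\infty(\Omega)$, the {\em diagonal} of $Q_m$, such that
$$
\tr(\phi Q_m)=\int_\Omega\phi\,q_m\,dt\qquad(\phi\in L^\infty(\Omega)).
$$
It depends linearly on $m$, and $q_1=1$.

\begin{lemma}\label{lem:local}
Let $m_\lambda=m(a)$, where $m:\RR^d\to[0,1]$ is continuous. Then, almost everywhere on $\Omega$,
$$
\alpha|q_m|^2\le W_m/W\qquad\mbox{and}\qquad\alpha|1-q_m|^2\le1-W_m/W .
$$
\end{lemma}

\proof
By (\ref{eq:riesz}) we have $Q_mQ_m^*\le\alpha^{-1}S_{m^2}\le\alpha^{-1}S_m$. So for relatively compact $G\subset\Omega$, (\ref{eq:average}) gives
$$
\Big|\int_Gq_m\Big|^2=|\tr(1_GQ_m1_G)|^2\le\frac{|G|}\alpha\tr(1_GS_m1_G)=\frac{|G|}\alpha\int_G\frac{W_m}W .
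$$
The first inequality follows by Lebesgue differentiation. For the second, replace $m$ by $1-m$.
\qed

Here is the main estimate. Note that it involves the weight only through $\kappa$.

\begin{proposition}\label{prop:BV}
If $\|m\|_\infty\le1$, then
$$
\Big|\int_\Omega q_m\,\frac{\partial\phi}{\partial t_d}\,dt\Big|\le3\kappa\,|\Omega'|\,\|\phi\|_\infty\qquad(\phi\in C_c^\infty(\Omega)).
$$
\end{proposition}

\proof
By (\ref{eq:tail}) we may assume that $m$ is supported in some $\Lambda_{N_0}$. Let $\|\phi\|_\infty\le1$ and $K_0=\supp\phi$. Put $\tau=\epsilon\theta$ and
$$
\rho(t)=\big(w(t)/w(t+\tau)\big)^{1/2},
$$
where $\epsilon>0$ is so small that $K_0+\tau\subset\Omega$ and $2^{-1/2}\le\rho\le2^{1/2}$ on $K_0$. Let $K$ be any compact set with $K_0\subset K\subset\Omega\cap(\Omega-\tau)$, let $F=\Omega\setminus K$, and define
$$
T=1_K\rho J_\tau,\qquad T'=J_{-\tau}\rho^{-1}1_{K_0}.
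$$
These operators belong to $\MM$, and they satisfy
$$
Tv_\lambda=e^{\lambda\cdot\tau}1_Kv_\lambda,\qquad TT'=1_{K_0},\qquad T'\phi T=\phi(\cdot-\tau).
$$
Consider $X=\phi TQ_mT'-\phi Q_m1_{K_0}$. Since $\|\phi T\|$ and $\|T'\|$ are at most $2^{1/2}$, we have $\|X\|\le3\kappa$. Moreover
$$
\tr X=\int_\Omega\big(\phi(t-\tau)-\phi(t)\big)q_m(t)\,dt .
$$

For $N\ge N_0$, let $P_N$ and $D_N$ be the multipliers with symbols $1_{\Lambda_N}$ and $e^{\lambda\cdot\tau}1_{\Lambda_N}$. Then $TQ_m=1_KQ_mD_N$ and $D_N=1_KD_N+1_FD_N=TP_N+1_FD_N$. Consequently
$$
\phi TQ_mT'-\phi Q_mTP_NT'=\phi Q_m1_FD_NT'.
$$
As $T=T1_{K+\tau}$, (\ref{eq:tail}) shows that $TP_N\to T$ in norm. Thus $X$ is the norm limit of the operators $\phi Q_m1_FD_NT'$, although $\|D_N\|$ may tend to infinity. Lemma \ref{lem:trace}(2) now gives $|\tr X|\le\|X\|\,|F|\le3\kappa|F|$.

Letting $K$ increase to $\Omega\cap(\Omega-\tau)$, we obtain
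$$
\Big|\int_\Omega\big(\phi(t-\tau)-\phi(t)\big)q_m(t)\,dt\Big|\le3\kappa\,|\Omega\setminus(\Omega-\tau)|\le3\kappa\,\epsilon\,|\Omega'|.
$$
It remains to divide by $\epsilon$ and let $\epsilon\to0$.
\qed

\subsection{Splitting the measure into blocks}

We now cut $\nu$ into blocks, each of which dominates $W$ at one distance from the boundary. This is the counterpart of the decomposition in \cite[Section 2.1]{JPP}. No doubling condition is needed here, because we may skip as many scales as we like.\\

\noindent{\bf Proof of Theorem \ref{thm:boundary}:}\quad
Suppose that $\Gamma=\{x\in\Omega':W(x,g^+(x))=\infty\}$ has positive measure. For $t\in\Omega$ consider the probability measure
$$
d\nu_t(a)=W(t)^{-1}e^{2a\cdot t}\,d\nu(a),
$$
and for $0<s<1$ write $t(x,s)=(x,(1-s)g^+(x)+sg^-(x))$.

Let $x\in\Gamma$. By lower semicontinuity, $W(t(x,s))\to\infty$ as $s\to0$, whereas $\int_{|a|\le N}e^{2a\cdot t}d\nu(a)$ is bounded on $\Omega$. So for fixed $N$ we have $\nu_{t(x,s)}\{|a|\le N\}\to0$ as $s\to0$. For fixed $s$, of course, $\nu_{t(x,s)}\{|a|>N\}\to0$ as $N\to\infty$.

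Start with $N_1=1$. Given $N_k$, dominated convergence allows us to choose first $s_k<1/k$ and then $N_{k+1}>N_k+1$ so that the block $B_k=\{N_k+1<|a|\le N_{k+1}\}$ satisfies
$$
\int_\Gamma\big(1-\nu_{t(x,s_k)}(B_k)\big)\,dx<2^{-k}.
$$
Summing over $k$, we see that $\nu_{t(x,s_k)}(B_k)\to1$ for almost every $x\in\Gamma$.

Let $m:\RR^d\to[0,1]$ be continuous, equal to $1$ on $B_k$ for even $k$ and to $0$ on $B_k$ for odd $k$. Since $W_m(t)/W(t)=\int m\,d\nu_t$, for almost every $x\in\Gamma$ we have
\begin{equation}\label{eq:osc}
\frac{W_m}W(t(x,s_{2j}))\rightarrow1,\qquad\frac{W_m}W(t(x,s_{2j+1}))\rightarrow0\qquad(j\to\infty).
\end{equation}

By Proposition \ref{prop:BV}, $\partial q_m/\partial t_d$ is a finite measure on $\Omega$. Hence, for almost every $x$, the function $s\mapsto q_m(t(x,s))$ agrees almost everywhere with a function of bounded variation on $(0,1)$ (see \cite[Section 3.11]{AFP}). In particular it has an essential limit $L(x)$ as $s\to0$. For almost every $x$ the inequalities of Lemma \ref{lem:local} hold at $t(x,s)$ for almost every $s$, and their right sides are continuous in $s$. So (\ref{eq:osc}) gives both $L(x)=1$ and $L(x)=0$ for almost every $x\in\Gamma$, a contradiction.
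\qed

\begin{remark}
{\rm Theorem \ref{thm:interval} also holds when $\Omega$ is a union of $k$ disjoint bounded open intervals. Convexity was used in Proposition \ref{prop:BV} only to estimate $|\Omega\setminus(\Omega-\tau)|$, which is now at most $k|\tau|$, and the last proof applies to each interval separately. The implication (2) $\Rightarrow$ (1) is then the theorem of Kozma and Nitzan \cite{KN}.}
\end{remark}

\section{Bases and the shape of the domain}\label{sec:shape}

In this section $d\ge2$, and a {\em facet} is a face of $\overline\Omega$ of dimension $d-1$. Riesz bases with real frequencies exist on centrally symmetric polytopes all of whose faces are centrally symmetric \cite{DL}. The first set without such a basis was found by Kozma, Nitzan and Olevskii \cite{KNO}. Wan \cite{wan} and Ortega-Cerd\`a \cite{OC} then treated the disc and the triangle, and \cite{OC} covers balls and all convex domains with $C^2$ boundary.

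\begin{theorem}\label{thm:shape}
Suppose that, for some weight $w$, the space $L^2_w(\Omega)$ has an unconditional basis $(e_\lambda)_{\lambda\in\Lambda}$ with $\Lambda\subset\CC^d$. Then almost every point of $\partial\Omega$ lies in a facet that is parallel to another facet.
\end{theorem}

\begin{corollary}\label{cor:ball}
Let $\Omega\subset\RR^d$, $d\ge2$, be a ball or a simplex, or more generally a bounded convex domain that is strictly convex, or has $C^2$ boundary, or has a facet parallel to no other. Then there is no weight $w$ for which $L^2_w(\Omega)$ has an unconditional basis of exponentials.
\end{corollary}

\proof
In each case the conclusion of Theorem \ref{thm:shape} fails. In the $C^2$ case it fails near a point of positive Gaussian curvature, for instance a point farthest from the origin.
\qed

The proof of the theorem moves a point across the boundary and compares the frame property on one side with the Riesz sequence property on the other. For real frequencies and $w\equiv1$ the result belongs to the circle of ideas of \cite{KNO,OC,wan}, and we claim no novelty for that case. The new difficulty is that exponents with large real part could take charge of the point as it approaches the boundary, so that nothing special happens when it crosses. Theorem \ref{thm:boundary} rules this out.

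\subsection{Mean square norms}

Identify a bounded sequence on $\ZZ^d$ with the distribution on $\TT$ having these coefficients in the orthonormal basis $(2\pi)^{-d/2}\eps_n$. Let $\BB$ be the Hilbert space obtained from the bounded sequences and the seminorm $\|f\|_\av^2=\Av_n|f_n|^2$, by factoring out null vectors and completing. Every point mass $\delta_p$ belongs to $\BB$, and $\|\delta_p\|_\av^2=(2\pi)^{-d}$. In the same way, let $\KK$ be obtained from the bounded sequences supported in some $\Lambda_N$, with $\|c\|_\av^2=\Av_\lambda|c_\lambda|^2$. Both inner products are written $(\cdot,\cdot)$.

The {\em frequency} of an index $n$ is $n$, and that of an index $\lambda$ is $b$. A matrix with rows and columns indexed by $\ZZ^d$ or by $\Lambda_N$ is called {\em local} if its entries decay faster than any power of the distance between the frequencies. Local matrices act on $\ell^2$ and $\ell^\infty$, and their products and adjoints are local.

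Let $X$ be local, let $x$ be bounded, and let $x_R$ be the truncation of $x$ to frequencies in $I_R$. Then $\|Xx_R-(Xx)_R\|_{\ell^2}^2=O(R^{d-1})$. Hence, for local $X,Y$ and bounded $x,y$,
\begin{equation}\label{eq:transfer}
(Xx,Yy)=\Lim\,(2R+1)^{-d}\langle Xx_R,Yy_R\rangle_{\ell^2}.
\end{equation}
So adjoints are preserved, and homogeneous norm inequalities for local matrices pass from $\ell^2$ to $\|\cdot\|_\av$. We call this {\em transference}.

Translations are local and act unitarily on $\BB$. Multiplication by a smooth function $\psi$ is local, with norm at most $\|\psi\|_\infty$. There is therefore a spectral measure $E$ on $\TT$, acting on $\BB$, with $\psi=\int\psi\,dE$. It satisfies $J_{-p}E(G)J_p=E(G+p)$.

With $\chi$ as in (\ref{eq:Stilde}) and real $m\in C_c(\RR^d)$, put
$$
Vc=\chi\sum_\lambda c_\lambda u_\lambda,\qquad A_mf=\big(m(a)\langle f,\chi u_\lambda\rangle\big)_{\lambda\in\Lambda}.
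$$
By Lemma \ref{lem:decay}, $A_m$ is local, and so is $V$ on each $\Lambda_N$. Choose continuous $m_N:\RR^d\to[0,1]$ with $m_N(a)=1$ for $|a|\le N$ and $m_N(a)=0$ for $|a|\ge N+1$. Write $A_N=A_{m_N}$, and let $Af=\lim_NA_Nf\in\KK$ whenever the limit exists. In that case $(Vc,f)=(c,Af)$ for every bounded $c$ supported in some $\Lambda_N$.

The limit exists in two cases. First, call a bounded sequence $f$ {\em interior} if, as a distribution, it has compact support in $\Omega$. If this support lies in the interior of a compact set $K\subset\Omega$, then Lemma \ref{lem:decay}(3) and transference give
\begin{equation}\label{eq:tail1}
\|Af-A_Nf\|_\av\le\eta_K(N)\|f\|_\av .
\end{equation}
Second, if $t\in\overline\Omega$ and $W(t)<\infty$, then (\ref{eq:nu}) shows that $A\delta_t$ exists and that
\begin{equation}\label{eq:tail2}
\|A\delta_t-A_N\delta_t\|_\av^2\le(2\pi)^{-d}\int_{|a|\ge N}e^{2a\cdot t}\,d\nu(a).
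\end{equation}

The next lemma extends the lower frame bound to a boundary point at which $W$ is finite.

\begin{lemma}\label{lem:inside}
Let $\gamma=(\alpha\inf_\Omega W)^{1/2}>0$. If $p\in\partial^+\Omega$ and $W(p)<\infty$, then
$$
\|A\delta_p-Af_0\|_\av\ge\gamma\|\delta_p\|_\av\qquad\mbox{for every interior }f_0 .
$$
\end{lemma}

\proof
Let $\psi\in C_c^\infty(\Omega)$, $0\le\psi\le1$. For $f\in\HH$, (\ref{eq:frame}) and Lemma \ref{lem:decay}(3) give
$$
\|A_N\psi f\|_{\ell^2}\ge\gamma\|\psi f\|-\eta_{\supp\psi}(N)\|f\|.
$$
By transference, $\|Af\|_\av\ge\gamma\|f\|_\av$ for all interior $f$.

Now let $f=\delta_p-f_0$ and $\tau=\epsilon\theta$. There is $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$, the distribution $J_\tau f=\delta_{p-\tau}-J_\tau f_0$ is interior and $J_\tau f_0$ is supported in a fixed compact subset of $\Omega$. We have
$$
e^{2a\cdot(p-\tau)}\le e^{2a\cdot p}+e^{2a\cdot(p-\epsilon_0\theta)},
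$$
and the right side is $\nu$-integrable. So (\ref{eq:tail1}) and (\ref{eq:tail2}) show that $\|(A-A_N)J_\tau f\|_\av\le r_N$, where $r_N\to0$ and $r_N$ is independent of $\epsilon$. Since $|\langle J_\tau f,\chi u_\lambda\rangle|=e^{-a\cdot\tau}|\langle f,\chi u_\lambda\rangle|$, it follows that
$$
\gamma\|f\|_\av=\gamma\|J_\tau f\|_\av\le\|AJ_\tau f\|_\av\le e^{(N+1)\epsilon}\|Af\|_\av+r_N .
$$
Let $\epsilon\to0$ and then $N\to\infty$. Finally $\|f\|_\av\ge\|\delta_p\|_\av$, because $\delta_p=\phi f$ for a smooth $\phi$ with $0\le\phi\le1$.
\qed

Moving in the opposite direction, we find that the lower Riesz bound does not need the upper part of the boundary. Put $Z=\partial\Omega\setminus\partial^+\Omega$.

\begin{lemma}\label{lem:outside}
Let $c$ be a bounded sequence supported in $\Lambda_N$, and suppose that $E(Z)Vc=0$. Then
$$
\alpha\|c\|_\av^2\le\sup\big\{\|\psi Vc\|_\av^2:\psi\in C_c^\infty(\Omega)\mbox{ real},\ \psi^2\le w\big\}.
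$$
\end{lemma}

\proof
Let $\zeta(G)=\|E(G)Vc\|_\av^2$. The supremum equals $\int_\Omega w\,d\zeta$. The function $\bar w=1_{\overline\Omega}/W$ is bounded and upper semicontinuous. Let $\tau=\epsilon\theta$ with $\epsilon>0$ small, and let $\psi$ be real and smooth with $\psi^2\ge\bar w(\cdot+\tau)$. For finitely supported $c'$ on $\Lambda_N$, (\ref{eq:riesz}) gives
$$
\|\psi Vc'\|^2\ge\int_\Omega\Big|\sum_\lambda c'_\lambda e^{-\lambda\cdot\tau}u_\lambda\Big|^2w\,dt\ge\alpha e^{-2N\epsilon}\|c'\|_{\ell^2}^2 .
$$
Applying transference and taking the infimum over $\psi$, we obtain
$$
\int\bar w(t+\tau)\,d\zeta(t)\ge\alpha e^{-2N\epsilon}\|c\|_\av^2 .
$$
As $\epsilon\to0$, the integrand tends to $w(t)$ on $\Omega$, and to $0$ on $\partial^+\Omega$ and outside $\overline\Omega$. Since $\zeta(Z)=0$, dominated convergence completes the proof.
\qed

\subsection{Choosing a boundary point}

Let $\mathcal C$ be the algebra of local matrices generated by the smooth functions on $\TT$ and the operators $VA_m$, $m\in C_c(\RR^d)$ real. It is separable in the operator norm.

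\begin{lemma}\label{lem:generic}
Let $\Gamma$ be the set of points of $\partial^+\Omega$ that lie in no facet parallel to another facet. Then, for almost every $p\in\Gamma$,
\begin{equation}\label{eq:generic}
E(Z)X\delta_p=0\qquad\mbox{for all }X\in\mathcal C .
\end{equation}
\end{lemma}

\proof
Conjugation by $J_p$ multiplies the $(n,n')$ entry of a matrix by $e^{i(n-n')\cdot p}$. So $p\mapsto J_pXJ_{-p}$ is norm continuous for local $X$, and the set
$$
\{J_pXJ_{-p}\delta_0:p\in\TT,\ X\in\mathcal C\}\subset\BB
$$
has a countable dense subset $(f_j)$. Define a finite measure on $\TT$ by
$$
\sigma(G)=\sum_j2^{-j}\frac{\|E(G)f_j\|_\av^2}{1+\|f_j\|_\av^2}.
$$
Since $E(Z)X\delta_p=J_{-p}E(Z-p)J_pXJ_{-p}\delta_0$, condition (\ref{eq:generic}) holds whenever $\sigma(Z-p)=0$. By Fubini's theorem it is enough to show that, for each fixed $y=(y',y_d)\in\RR^d$, the set $\{p\in\Gamma:p+y\in Z\}$ is null.

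If $p=(x,g^+(x))$ is in this set, then either $x+y'\in\partial\Omega'$, which confines $x$ to a null set, or
$$
H(x):=g^+(x)+y_d-g^-(x+y')=0 .
$$
The function $H$ is concave on $\Omega'\cap(\Omega'-y')$, so $\{H\ge0\}$ is convex and its boundary is null. Suppose that $H(x)=0$ at an interior point $x$ of this set. Then $H$ has a local minimum at $x$, and so it vanishes near $x$. Hence $g^+$ and $g^-(\cdot+y')$ are both affine near $x$, with the same gradient. But then $p$ lies in a facet parallel to another facet, which is excluded.
\qed

\noindent{\bf Proof of Theorem \ref{thm:shape}:}\quad
Suppose that $\Gamma$ has positive measure. By Theorem \ref{thm:boundary} and Lemma \ref{lem:generic} there is a point $p\in\Gamma$ that satisfies both $W(p)<\infty$ and (\ref{eq:generic}).

Let $\KK_0$ be the linear span of the vectors $A_mX\delta_p$, with $X\in\mathcal C$ and real $m\in C_c(\RR^d)$. Let $\KK_1$ be the closed span of the vectors $A(\psi X\delta_p)$, with $X\in\mathcal C$ and $\psi\in C_c^\infty(\Omega)$. The closure $\overline{\KK_0}$ contains both $\KK_1$ and $A\delta_p$, while $A\delta_p\notin\KK_1$ by Lemma \ref{lem:inside}. So there is a unit vector $c_0\in\overline{\KK_0}$ orthogonal to $\KK_1$.

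Let $c\in\KK_0$. Then $Vc=X\delta_p$ for some $X\in\mathcal C$, so $E(Z)Vc=0$. Let $\psi\in C_c^\infty(\Omega)$ be real with $\psi^2\le w$. Then $A(\psi^2Vc)\in\KK_1$. Moreover $\|A\psi f\|_\av\le\beta^{1/2}\|f\|_\av$ for bounded $f$, by (\ref{eq:frame}) and transference. Therefore
$$
\|\psi Vc\|_\av^2=\big(c,A(\psi^2Vc)\big)=\big(c-c_0,A(\psi^2Vc)\big)\le\beta^{1/2}\|c-c_0\|_\av\|\psi Vc\|_\av .
$$
Lemma \ref{lem:outside} now yields $\alpha\|c\|_\av^2\le\beta\|c-c_0\|_\av^2$ for all $c\in\KK_0$. Letting $c\to c_0$, we arrive at a contradiction.
\qed

\begin{remark}
{\rm For $d\ge2$, Theorems \ref{thm:boundary} and \ref{thm:shape} give necessary conditions only, and we do not describe all the pairs $(\Omega,w)$ that admit a basis. For instance, we do not know whether the weight on a square may degenerate at a vertex.}
\end{remark}

\section{An application}\label{sec:applic}

Consider the diagonal system
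\begin{equation}\label{eq:system}
\frac{dx_k}{dt}=\lambda_kx_k+r_ky(t),\qquad x_k(0)=0,\qquad0\le t\le T,
\end{equation}
with state space $\ell^2$, complex numbers $\lambda_k$ and $r_k$, and a scalar input $y$. We measure inputs in $L^2_\omega(0,T)$, where $1/\omega$ is a weight on $(0,T)$. The final state is
$$
\Phi y=\Big(r_k\int_0^Te^{\lambda_k(T-t)}y(t)\,dt\Big)_k .
$$
Boundedness of $\Phi:L^2_\omega(0,T)\to\ell^2$ is the admissibility property related to Laplace--Carleson embeddings in \cite[Section 4]{JPP}, here in finite time. Surjectivity is exact controllability. Theorem \ref{thm:interval} tells us when exact controllability can hold without any redundancy in the inputs.

\begin{corollary}
The following are equivalent:
\begin{enumerate}
\item There is an admissible system (\ref{eq:system}) for which every state in $\ell^2$ is reached at time $T$ by exactly one input in $L^2_\omega(0,T)$.
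\item $\omega\asymp1$.
\end{enumerate}
\end{corollary}

\proof
Under the bilinear pairing $\int fy\,dt$, the dual of $L^2_\omega$ is $L^2_{1/\omega}$. So $\Phi$ is an isomorphism if and only if the functions $r_ke^{\lambda_k(T-t)}$ form a Riesz basis of $L^2_{1/\omega}(0,T)$. By Theorem \ref{thm:interval} this forces $\omega\asymp1$. For the converse, take $\lambda_k=2\pi ik/T$ and $r_k=1$ for $k\in\ZZ$.
\qed

\end{document}
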